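\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem*{DH}{Theorem (Douady--Hubbard)}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}

\def\C{\mathbb{C}}
\def\bC{\mathbf{C}}
\def\hC{\widehat{\mathbf{C}}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}
\def\ind{\operatorname{ind}}

\title{Parameter space for families of polynomial-like mappings with several critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider analytic families of polynomial-like mappings with compact connectedness locus and as many parameters as critical points. With two or more critical points the straightening map is in general discontinuous. We prove that it has a degree all the same: every polynomial with connected Julia set is taken the same finite number of times, counted with multiplicity. This extends to all degrees a theorem of Douady and Hubbard on quadratic-like families. As an application, we show that the connectedness loci of all quadratic mapping schemes are universal for families of rational maps, and that real families contain baby Tricorns.
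\end{abstract}

\section{Introduction}
Let $f:U'\to U$ be a polynomial-like mapping of degree $d$, that is, a proper holomorphic map of degree $d\ge2$ between discs $U'\Subset U$. Its filled Julia set consists of the points which can be iterated forever. Douady and Hubbard \cite{DH} showed that $f$ is \emph{hybrid equivalent} to a polynomial: the two maps are conjugate by a quasiconformal map whose $\bar\partial$-derivative vanishes a.e.\ on the filled Julia set. For an analytic family $(f_\la)_{\la\in\Lambda}$, let $M_f$ be the set of parameters with connected filled Julia set. One obtains a \emph{straightening map}
$$\chi:M_f\to\cC_d,$$
where $\cC_d$ is the connectedness locus of the monic centred polynomials of degree $d$. In degree $2$ this map is well understood.

\begin{DH}
Let $d=2$, let $\Lambda$ be a disc, and let $M_f$ be compact and non-empty. Then $\chi$ is a branched covering of the Mandelbrot set. Its degree is the number of parameters, counted with multiplicity, for which the critical point is fixed.
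\end{DH}

This theorem produces the baby Mandelbrot sets, and underlies McMullen's proof that they occur in every bifurcation locus \cite{Mc}. Lomonaco \cite{Lo} proved its analogue for parabolic-like mappings of degree $2$. In both settings one extends $\chi$ continuously to $\Lambda$, shows that the fibres are discrete, and counts their points.

For $d\ge3$ the first step fails. A cubic-like family with discontinuous $\chi$ is already given in \cite{DH}, and Inou \cite{I} showed that discontinuity is the rule. To our knowledge it has remained open whether any form of the theorem survives, and even whether $\chi$ is onto. The known results concern particular families. Inou and Kiwi \cite{IK} conjectured that $\chi$ is onto for primitive renormalizations of polynomials, and Shen and Wang \cite{SW} proved this by constructing the tuned polynomial; see also \cite{W,IW}. Such a construction yields some polynomial, but cannot place it in a prescribed family.

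We will prove that \emph{in every degree, if $M_f$ is compact and there are as many parameters as critical points, then all fibres of $\chi$ have the same finite number of points, counted with multiplicity; this number is computed from the centres of the family} (see Thm.~\ref{main}).

The idea comes from the proof of discreteness of fibres in \cite{Lo}, which follows Lyubich \cite{Ly1}. There the Beltrami form of a holomorphic tubing is spread by one \emph{fixed} map instead of by $f_\la$, so that it depends holomorphically on $\la$. We do this for every $g\in\cC_d$. It turns the equation $\chi(\la)=g$ into $d-1$ holomorphic equations, whose solutions can be counted without any continuity of $\chi$.

As an application we extend McMullen's theorem to several interacting critical points (see Thm.~\ref{univ}). Gauthier \cite{G} treated the case without interaction, where the model is a product of Mandelbrot sets and the quadratic theory applies. Milnor \cite{Mi} observed Tricorn-like sets among real cubic polynomials, and Inou and Mukherjee \cite[\S1]{IM} expect them in every family with two critical orbits exchanged by an antiholomorphic involution. We confirm this near transverse Misiurewicz parameters, and show that the whole Tricorn occurs (see Cor.~\ref{tricorn}).

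\section{Definitions and statement of the results}
We begin with mapping schemes, analytic families and their tubings. After an example, we outline the proof and state the two theorems.

\subsection{Mapping schemes}
A \emph{mapping scheme} consists of a finite set $I$, a map $\sigma:I\to I$ and integers $d_i\ge2$, $i\in I$. Set
$$k=\sum_i(d_i-1),\qquad \bC=I\times\C,\qquad \hC=I\times\widehat\C,\qquad \Omega=I\times\{1<|z|\le\infty\}.$$
A \emph{disc} in $\bC$ consists of one Jordan domain in each fibre. Changes of coordinates preserve each fibre and fix $\infty$, while the dynamics sends the fibre $i$ to the fibre $\sigma(i)$. Derivatives and Laurent expansions are read fibre by fibre, and integrals are summed over the fibres.

Let $\cP\cong\C^k$ be the space of maps $g(i,z)=(\sigma(i),g_i(z))$ with $g_i$ monic and centred of degree $d_i$. We call them polynomials. Let $K(g)$ be the set of points with bounded orbit, and let $\cC\subset\cP$ be the set of $g$ whose critical points all lie in $K(g)$. Put $Z(i,z)=(\sigma(i),z^{d_i})$. For $g\in\cC$ the inverse B\"ottcher map
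$$B_g:\Omega\to\hC\setminus K(g),\qquad B_g(z)=z+O(1/z),$$
is a conformal conjugacy from $Z$ to $g$. When $I$ is a point, $\cC=\cC_d$.

\subsection{Analytic families and the map $\chi$}
Fix $r>1$, and set $V=I\times\{|z|<r\}$, $V'=Z^{-1}(V)$ and $V''=Z^{-1}(V')$.

\begin{defi}\label{family}
An \emph{analytic family} over a complex manifold $\Lambda$ consists of discs $U'_\la\Subset U_\la\subset\bC$ and proper maps $f_\la:U'_\la\to U_\la$, of degree $d_i$ on the fibre $i$, such that:
\begin{enumerate}
\item $f_\la(z)$ is holomorphic on a neighbourhood of $\{(\la,z):z\in\overline{U'_\la}\}$, and $f_\la$ has no critical point on $\partial U'_\la$;
\item the family is equipped with a \emph{tubing}, that is, with quasiconformal homeomorphisms $T_\la:\hC\setminus V'\to\hC\setminus U'_\la$ satisfying
$$T_\la(\partial V)=\partial U_\la,\qquad f_\la\circ T_\la=T_\la\circ Z\quad\text{on }\partial V',$$
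continuous in $(\la,z)$, and with Beltrami forms continuous in $L^\infty$.
\end{enumerate}
\end{defi}

Let $K_\la$ be the filled Julia set of $f_\la$, and let $M_f$ be the set of $\la$ for which it contains all the critical points. For $\la\in M_f$ the tubing lifts to a quasiconformal map $T_\la:\Omega\to\hC\setminus K_\la$ conjugating $Z$ to $f_\la$. There is a unique quasiconformal map $h_\la$ of $\hC$ such that $\bar\partial h_\la=0$ a.e.\ on $K_\la$ and $h_\la\circ T_\la$ is conformal, of the form $z+O(1/z)$. The map $h_\la f_\la h_\la^{-1}$ is the restriction of a polynomial $g\in\cC$, and $h_\la\circ T_\la=B_g$. We set $\chi(\la)=g$.

\begin{defi}
The family is \emph{proper} if $\dim\Lambda=k$, the set $M_f$ is compact, and $\Lambda$ has no compact analytic subset of positive dimension.
\end{defi}

A parameter is a \emph{centre} if $f_\la$ has a single critical point in each fibre and maps critical points to critical points. Equivalently, $\chi(\la)=Z$. For a map $f$ close to a centre, let $c_i$ be the barycentre of its critical points in the fibre $i$. The centres are then the zeros of
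$$E(f)=\big(f(c_i)-c_{\sigma(i)},\,f'(c_i),\dots,f^{(d_i-2)}(c_i)\big)_{i\in I}\in\C^k.$$

\subsubsection{Remarks about the definitions}
The polynomial hybrid equivalent to $f_\la$ is unique only up to finitely many rotations, and the tubing makes a choice among them. We do not ask it to be holomorphic in $\la$. Any tubing which is continuous in the $C^1$ topology will do. The last condition in the definition of a proper family holds for every open subset of $\C^k$ or of a Stein manifold.

\subsection{Example}
There are four schemes with $k=2$, as in \cite{Mi}. One is the cubic family. In the other three $I=\{1,2\}$ and $g_i(z)=z^2+\alpha_i$. If $\sigma$ is the identity, $\cC$ is the square of the Mandelbrot set. If $\sigma$ is constant, we get the capture locus. If $\sigma$ exchanges $1$ and $2$, then $\cC$ is the connectedness locus of the biquadratic maps $(z^2+\alpha_1)^2+\alpha_2$, and its slice $\alpha_1=\overline{\alpha_2}$ is the Tricorn. Only the product is covered by the quadratic theory.

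\subsection{Review and overview}
In Section \ref{tub} we mate a fixed $g\in\cC$ with the external dynamics of $f_\la$, in the manner of \cite{DH}. The difference between this mating and $f_\la$ is measured by a function $u^g_\la$, which is holomorphic in $\la$ and vanishes exactly on $\chi^{-1}(g)$.

In Section \ref{fib} we show that $k$ linear conditions suffice to detect its vanishing. The space involved is the vertical tangent space, introduced in degree $2$ by Lyubich \cite{Ly2}. We compute its dimension with Thurston's contraction principle for quadratic differentials, in the spirit of Epstein \cite{E}. The complex structure of hybrid classes with several critical points is also the subject of the recent preprint \cite{LSW}. We do not use it, and we claim no priority for this local part.

The new step is in Section \ref{deg}, where different hybrid classes are compared. If $g_n\to g$, the functions $u^{g_n}$ need not converge to $u^g$. However, every limit differs from $u^g$ by a deformation supported on $K(g)$, and this deformation can be undone without changing the number of zeros. We obtain:

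\begin{teor}\label{main}
Let $(f_\la)_{\la\in\Lambda}$ be a proper family with $M_f\neq\emptyset$, over any mapping scheme. The fibres of $\chi:M_f\to\cC$ are finite, each $\la\in M_f$ has an integer multiplicity $i_\la(\chi)\ge1$, and
$$\cD=\sum_{\chi(\la)=g}i_\la(\chi)$$
does not depend on $g\in\cC$. The number $\cD$ equals the number of centres, counted with their multiplicities as zeros of $\la\mapsto E(f_\la)$. In particular $\chi$ is onto, $M_f$ has at most $\cD$ connected components, and $\chi$ is a bijection if $\cD=1$.
\end{teor}

Now let $(F_t)_{t\in X}$ be a holomorphic family of rational maps. A \emph{baby $\cC$} is the connectedness locus of a proper family with $\cD=1$, parametrized by a $k$-dimensional ball embedded in $X$, whose maps are restrictions of iterates of $F_t$ to disjoint discs. Thus a baby $\cC$ is compact and connected, and straightening is a bijection from it onto $\cC$. By \cite{I} one cannot ask for a homeomorphism in general.

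Marked critical points $c_1(t),\dots,c_m(t)$ are \emph{free} if, for at least one parameter, they are distinct and simple, no $F_t^j(c_i)$ with $j\ge1$ is critical, and no $c_i$ lies in the forward orbit of a critical value. Let $\mathcal T_i$ be the bifurcation current of $c_i$. In Section \ref{baby} we prove:

\begin{teor}\label{univ}
Let $(F_t)$ be a holomorphic family of rational maps of degree $d\ge2$ over a connected manifold, with free critical points $c_1,\dots,c_m$. Let $\cC$ be the connectedness locus of any mapping scheme with $I=\{1,\dots,m\}$ and all $d_i=2$. Then every neighbourhood of every point of $\operatorname{supp}(\mathcal T_1\wedge\dots\wedge\mathcal T_m)$ contains a baby $\cC$.
\end{teor}

\section{Tubings and the defect of a polynomial}\label{tub}
Throughout Sections \ref{tub}--\ref{deg} the family is proper. Here we lift its tubing, use it to define the functions $u^g_\la$, and then prove that they are holomorphic in $\la$.

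\subsection{Lifting the tubing}
Replace $\Lambda$ by a smaller neighbourhood of $M_f$, so that the critical values of $f_\la$ lie in $U'_\la$ and all the $U_\la$ lie in a fixed disc $\{|z|<R/2\}$. Fix an open set $\Lambda'$ with $M_f\subset\Lambda'\Subset\Lambda$.

The set $U''_\la=f_\la^{-1}(U'_\la)$ is a disc containing the critical points. Hence the tubing lifts once, to a map $T_\la:\hC\setminus V''\to\hC\setminus U''_\la$ which is still continuous in $(\la,z)$. Let $\mu_\la$ be the Beltrami form on $\Omega$ which equals that of $T_\la$ outside $V'$ and is $Z$-invariant on $V'\cap\Omega$. It equals that of the lifted tubing outside $V''$, and it is continuous in $L^\infty$.

Let $\cH$ be the Hardy space of functions holomorphic on $I\times\{R<|z|\le\infty\}$ and vanishing at $\infty$. Its norm $\|\cdot\|$ is the $L^2$ norm on $|z|=R$.

\begin{defi}
A holomorphic function $u$ on $\hC\setminus\overline{U''_\la}$ vanishing at $\infty$ is \emph{vertical over $\la$} if $\psi=\id+u$ is injective and there is a holomorphic map $G$, defined on the disc enclosed by $\psi(\partial U'_\la)$, such that
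$$G\circ\psi=\psi\circ f_\la\quad\text{on }U'_\la\setminus\overline{U''_\la}.$$
We regard $u$ as an element of $\cH$.
\end{defi}

\subsection{Spreading the tubing by a fixed polynomial}
Fix $g\in\cC$. A \emph{twist} of $g$ is a family $\nu=(\nu_\la)_{\la\in\overline{\Lambda'}}$ of $g$-invariant Beltrami forms supported on $K(g)$, of norm less than $1$, and continuous in $L^\infty$. Let $\phi_\la$ be a quasiconformal map of $\hC$ with Beltrami form
$$(B_g)_*\mu_\la\ \text{ off }K(g),\qquad \nu_\la\ \text{ on }K(g).$$
The map $\psi_\la=\phi_\la\circ B_g\circ T_\la^{-1}$ is conformal outside $\overline{U''_\la}$. We normalize $\phi_\la$ by requiring $\psi_\la(z)=z+O(1/z)$, and define the \emph{defect}
$$u^{g,\nu}_\la=\psi_\la-\id.$$
The Beltrami form of $\phi_\la$ is $g$-invariant on the disc $V'_g=K(g)\cup B_g(V'\cap\Omega)$. So $G_\la=\phi_\la g\phi_\la^{-1}$ is holomorphic on $\phi_\la(V'_g)$, and $u^{g,\nu}_\la$ is vertical over $\la$. It depends continuously on $\la$ and $\nu$. For $\nu=0$ it is defined on all of $\Lambda$, and we write $u^g_\la$.

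\begin{prop}\label{zeros}
If $u^{g,\nu}_\la=0$, then $\la\in M_f$. Moreover, $u^g_\la=0$ if and only if $\la\in M_f$ and $\chi(\la)=g$.
\end{prop}
\begin{proof}
If $\psi_\la=\id$, then $G_\la=f_\la$ on $U'_\la\setminus\overline{U''_\la}$, hence on $U'_\la$. So $\phi_\la$ conjugates $g$ to $f_\la$, and $\la\in M_f$. The map $\phi_\la\circ B_g$ is then the full lift of $T_\la$. When $\nu=0$ this shows that $\phi_\la^{-1}=h_\la$, so $\chi(\la)=g$.

Conversely, let $\chi(\la)=g$. Then $h_\la^{-1}=T_\la\circ B_g^{-1}$ off $K(g)$, and $h_\la^{-1}$ is conformal a.e.\ on $K(g)$. Thus $\phi_\la=h_\la^{-1}$ and $\psi_\la=\id$.
\end{proof}

\subsection{Analyticity of the defect}
\begin{prop}\label{holo}
For each $g\in\cC$, the map $\Lambda\to\cH$, $\la\mapsto u^g_\la$, is holomorphic.
\end{prop}
\begin{proof}
Near a given $\la_0$ we construct a holomorphic tubing, and check that it gives the same defect. Choose $r^{1/2}<r_1<r$, and set $W=I\times\{|z|<r_1\}$ and $W'=Z^{-1}(W)$. The curves $T_{\la_0}(\partial W')$ lie in $U'_{\la_0}\setminus\overline{U''_{\la_0}}$. Let $\beta$ be a smooth cut-off function, equal to $1$ near these curves and compactly supported in this open set. For $\la$ near $\la_0$, let $j_\la$ be the branch of $f_\la^{-1}\circ f_{\la_0}$ close to the identity near the support of $\beta$. Put
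$$\widetilde T_\la=\big(\id+\beta\cdot(j_\la-\id)\big)\circ T_{\la_0}\quad\text{on }\hC\setminus W'.$$
This map is quasiconformal, its Beltrami form is holomorphic in $\la$, and $f_\la\circ\widetilde T_\la=\widetilde T_\la\circ Z$ on $\partial W'$.

The map $\theta=T_\la^{-1}\circ\widetilde T_\la$ commutes with $Z$ on $\partial W'$. On $\overline W\setminus W'$ we can write $\theta(z)=ze^{w(z)}$ with $w$ uniformly small. Extend $w$ to $W'\cap\Omega$ by the rule $w\circ Z=d_i\,w$. This extends $\theta$, by successive lifts, to a quasiconformal homeomorphism of $\Omega$ commuting with $Z$ on $W'\cap\Omega$. Since $\log|z|$ obeys the same rule, $|w(z)|\le\frac12\log|z|$ there. Hence $\theta$ moves points near the unit circle by a bounded hyperbolic distance.

It follows that $B_g\theta B_g^{-1}$ extends by the identity on $K(g)$ to a homeomorphism $\Theta$. By Rickman's lemma \cite[Ch.~I, Lemma 2]{DH}, a homeomorphism which is quasiconformal off a compact set and equals the identity on it is quasiconformal, with zero dilatation a.e.\ on that set. So the Beltrami form of $\phi_\la\circ\Theta$ is $0$ on $K(g)$ and $(B_g)_*\theta^*\mu_\la$ elsewhere.

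The form $\theta^*\mu_\la$ is obtained by spreading the Beltrami form of $\widetilde T_\la$ by $Z$, so it is holomorphic in $\la$. By the Ahlfors--Bers theorem, $\phi_\la\circ\Theta$ is holomorphic in $\la$ up to an affine normalization. Finally, for $|z|\ge R/2$,
$$\psi_\la=\phi_\la\circ\Theta\circ B_g\circ\widetilde T_\la^{-1}=(\phi_\la\circ\Theta)\circ B_g\circ T_{\la_0}^{-1}.$$
The normalization is read from the first two Laurent coefficients, so it is holomorphic too.
\end{proof}

\section{Properties of the fibres of $\chi$}\label{fib}
We first compute the dimension of the space of infinitesimal vertical functions. Next we show that small vertical functions are close to this space. From this we derive the multiplicities.

\subsection{The vertical tangent space}
Write $f=f_\la$ and $L u=u\circ f-f'u$. Let $N_\la\subset\cH$ be the space of holomorphic functions $u$ on $\hC\setminus\overline{U''_\la}$, vanishing at $\infty$, for which $Lu$ extends holomorphically from $U'_\la\setminus\overline{U''_\la}$ to $U'_\la$.

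Choose a smooth disc $D^+$ with $\overline{U'_\la}\subset D^+\Subset U_\la$, and set $D=f^{-1}(D^+)$ and $\gamma=\partial D$. Then $\overline{U''_\la}\subset D\Subset U'_\la$. Let $\cA$ be the Banach space of functions continuous on $\overline D$ and holomorphic in $D$. For $\Phi$ meromorphic in $D$ and continuous up to $\gamma$, put
$$f_*\Phi(w)=\sum_{f(z)=w}\frac{\Phi(z)}{f'(z)^2},\qquad w\in D^+.$$
We use two facts. The first is the contraction principle:
\begin{equation}\label{contr}
\text{if $\Phi$ is integrable and $f_*\Phi=\Phi$ on $D$, then $\Phi=0$.}
\end{equation}
Indeed $\int_{D^+}|f_*\Phi|\le\int_D|\Phi|=\int_D|f_*\Phi|$. So $f_*\Phi$ vanishes on $D^+\setminus D$, and hence everywhere.

For the second, suppose that $f_*\Phi$ has no pole outside $D$, and that $u$ is holomorphic near $\overline{D^+}\setminus D$. The substitution $w=f(z)$ and Cauchy's theorem give
\begin{equation}\label{dual}
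\oint_\gamma Lu\,\frac{\Phi}{f'}\,dz=\oint_\gamma u\,(f_*\Phi-\Phi)\,dz.
\end{equation}

\begin{prop}\label{dim}
For every $\la\in\Lambda$, $\dim N_\la=k$.
\end{prop}
\begin{proof}
For $q\in\cA$ set $\nabla q=f_*(f'q)-f'q$. The first term equals
$$\frac1{2\pi i}\oint\frac{q(z)\,dz}{f(z)-w},$$
the integral being taken over the components of $\gamma$ sent to the fibre of $w$. It is holomorphic on $D^+\supset\overline D$, so it defines a compact operator on $\cA$. Multiplication by $f'$ is Fredholm of index $-k$, because $f'$ has $k$ zeros in $D$ and none on $\gamma$. Thus $\nabla$ has index $-k$. It is injective by \eqref{contr}, so its range is closed and of codimension $k$.

For $u\in N_\la$, the functional $\ell_u(q)=\oint_\gamma uq\,dz$ vanishes on this range by \eqref{dual}. It determines the Laurent coefficients of $u$, so $u\mapsto\ell_u$ is injective.

Conversely, let $\ell\in\cA^*$ vanish on the range. For $z\notin\overline D$ define $u(z)=\frac1{2\pi i}\,\ell\big(1/(z-\cdot)\big)$, where the test function is $0$ in the other fibres. Let $\gamma_1$ be constructed like $\gamma$, from a slightly larger disc. By Cauchy's formula, $\ell(q)=\oint_{\gamma_1}uq\,dz$ for all $q$ holomorphic in $U'_\la$. If $q$ is a polynomial in each fibre, then $\nabla q$ is holomorphic in $U'_\la$, and \eqref{dual} on $\gamma_1$ gives
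$$\oint_{\gamma_1}Lu\cdot q\,dz=\ell(\nabla q)=0.$$
Therefore $Lu$ extends to a holomorphic function $v$ on $U'_\la$. The formula $u=(u\circ f-v)/f'$ continues $u$ to $\hC\setminus\overline{U''_\la}$, so $u\in N_\la$. Polynomials are dense in $\cA$, hence $\ell=\ell_u$.
\end{proof}

\subsection{Small vertical functions}
\begin{prop}\label{cpt}
Let $\la_n\to\la$ in $\Lambda$ and $u_n\ne0$. Assume that either
\begin{enumerate}
\item[(a)] $u_n\in N_{\la_n}$, or
\item[(b)] $u_n$ is vertical over $\la_n$, with associated map $G_n$, and $\|u_n\|\to0$.
\end{enumerate}
Then along a subsequence $u_n/\|u_n\|$ converges in $\cH$ to some $u\in N_\la$. In case (b), moreover, $(G_n-f_{\la_n})/\|u_n\|\to Lu$ uniformly on $\overline D$.
\end{prop}
\begin{proof}
Write $f_n=f_{\la_n}$, and let $S$ be a thin compact neighbourhood of $\gamma$. For large $n$, the set $S$ lies in $U'_{\la_n}\setminus\overline{U''_{\la_n}}$ and $f_n(S)$ lies outside $D$. We claim that
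\begin{equation}\label{lin}
u_n\circ f_n-Q_nu_n=v_n\quad\text{on }S,
\end{equation}
where $v_n$ is holomorphic near $S\cup D$ and $Q_n\to f'$ uniformly on $S$.

In case (a), take $Q_n=f_n'$. In case (b), the normalized univalent maps $\psi_n=\id+u_n$ form a normal family. So they converge to the identity locally uniformly off $\overline{U''_\la}$. Then $G_n=\psi_nf_n\psi_n^{-1}\to f$ locally uniformly on $U'_\la\setminus\overline{U''_\la}$, and on $U'_\la$ by the maximum principle. The relation $G_n\circ\psi_n=\psi_n\circ f_n$ is exactly \eqref{lin}, with
$$v_n=G_n-f_n,\qquad Q_n(z)=\int_0^1G_n'(z+tu_n(z))\,dt.$$

Let $m_n=\max_\gamma|u_n|>0$. Then $|u_n|\le m_n$ outside $D$. By \eqref{lin}, $|v_n|\le Cm_n$ on $\gamma$, and therefore on $D$. Since $f'$ has no zero on $S$, solving \eqref{lin} for $u_n$ gives $|u_n|\le C'm_n$ on $S\cap D$.

So $u_n/m_n$ is bounded on a neighbourhood of $\hC\setminus D$. A subsequence converges, uniformly on $\hC\setminus D$, to a function $u_*$ with $\max_\gamma|u_*|=1$. By \eqref{lin}, $v_n/m_n$ converges on $\gamma$, hence on $\overline D$, to a holomorphic extension of $Lu_*$. As in the preceding proof, $u_*$ continues to an element of $N_\la$. Finally $\|u_n\|/m_n\to\|u_*\|>0$, and we take $u=u_*/\|u_*\|$.
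\end{proof}

Let $\pi_\la:\cH\to N_\la$ be the orthogonal projection.

\begin{cor}\label{bundle}
The projection $\pi_\la$ is continuous in norm, so the spaces $N_\la$ form a continuous complex vector bundle $N$ of rank $k$. There is $\eps>0$ such that $\|\pi_\la u\|\ge\|u\|/2$ whenever $\la\in\overline{\Lambda'}$ and $u$ is vertical over $\la$ with $\|u\|\le\eps$.
\end{cor}
\begin{proof}
Let $\la_n\to\la$. By case (a), orthonormal bases of $N_{\la_n}$ subconverge to an orthonormal $k$-frame in $N_\la$, which is a basis by Prop.~\ref{dim}. This gives the first claim. If the second failed, case (b) would give a unit vector $u\in N_\la$ with $\|\pi_\la u\|\le1/2$.
\end{proof}

\subsection{Discreteness of fibres and multiplicities}\label{mult}
By Props.~\ref{zeros} and \ref{holo}, $\chi^{-1}(g)$ is an analytic subset of $\Lambda$ contained in the compact set $M_f$. Therefore it is finite.

Let $\chi(\la_0)=g$. By Cor.~\ref{bundle}, for $\la$ near $\la_0$ we have
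\begin{equation}\label{third}
\|\pi_{\la_0}u^g_\la\|\ge\|u^g_\la\|/3.
\end{equation}
So $\la\mapsto\pi_{\la_0}u^g_\la\in N_{\la_0}$ is a holomorphic map between manifolds of dimension $k$, with an isolated zero at $\la_0$. Its local degree is a positive integer. This is the multiplicity $i_{\la_0}(\chi)$.

\section{The map $\chi$ has a constant degree over the connectedness locus $\cC$}\label{deg}
We express the number of points in a fibre as an index, and prove that this index is locally constant in $g$. We then compute it at $g=Z$, and conclude by the connectedness of $\cC$.

\subsection{The index of a vertical family}
A \emph{vertical family} is a continuous map $u:\overline{\Lambda'}\to\cH$, without zeros on $\partial\Lambda'$, such that $u_\la$ is vertical over $\la$. Every $u^{g,\nu}$ is a vertical family, by Prop.~\ref{zeros}.

Choose $0<\delta<\min(\eps/2,\min_{\partial\Lambda'}\|u_\la\|)$, and set $O=\{\la\in\Lambda':\|u_\la\|<\delta\}$. By Cor.~\ref{bundle}, the section $s_\la=\pi_\la u_\la$ of $N$ over $\overline O$ has the same zeros as $u$, and $\|s_\la\|\ge\delta/2$ on $\partial O$. Let $\ind(u)$ be the Euler number of $s$ over $O$, that is, the signed number of zeros of a small generic perturbation of $s$. It depends only on $s$ near its zero set, and so not on $\delta$.

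\begin{prop}\label{index}
The index is locally constant on the space of vertical families, with the uniform topology. Moreover,
$$\ind(u^{g,\nu})=\ind(u^g)=\sum_{\chi(\la)=g}i_\la(\chi).$$
\end{prop}
\begin{proof}
Let $u'$ be a vertical family within $\delta/4$ of $u$. Its zeros lie in $O$, and $\|u'_\la\|<\eps$ on $\overline O$. Hence $\ind(u')$ is the Euler number of $s'_\la=\pi_\la u'_\la$ over $O$. On $\partial O$ we have $\|s'-s\|<\|s\|$, so the linear homotopy from $s$ to $s'$ has no zero there. Thus $\ind(u')=\ind(u)$.

The families $u^{g,t\nu}$, $t\in[0,1]$, form a path of vertical families. This proves the first equality.

Near a zero $\la_0$ of $u^g$, trivialize $N$ by the maps $\pi_{\la_0}:N_\la\to N_{\la_0}$. The section $s$ becomes $\pi_{\la_0}\pi_\la u^g_\la=\pi_{\la_0}u^g_\la+o(\|u^g_\la\|)$. By \eqref{third} and Rouch\'e's theorem, its local index is $i_{\la_0}(\chi)$. This proves the second equality.
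\end{proof}

\subsection{Limits of defects are twisted defects}
\begin{prop}\label{limit}
Let $g_n\to g$ in $\cC$. There is a twist $\nu$ of $g$ such that, along a subsequence, $u^{g_n}\to u^{g,\nu}$ uniformly on $\overline{\Lambda'}$. Consequently $g\mapsto\ind(u^g)$ is locally constant on $\cC$.
\end{prop}
\begin{proof}
Let $\phi_{n,\la}$ be the map used to define $u^{g_n}_\la$, normalized now to fix $0,1,\infty$ in each fibre. For $\la,\la'\in\overline{\Lambda'}$ these maps are uniformly quasiconformal. Also, the dilatation of $\phi_{n,\la}\circ\phi_{n,\la'}^{-1}$ is bounded by a number $K(\la,\la')$ which depends only on $\mu_\la$ and $\mu_{\la'}$, and tends to $1$ as $\la'\to\la$. So the sequence is equicontinuous on $\overline{\Lambda'}\times\hC$.

Pass to a subsequence converging uniformly to a family $\phi_\la$. The dilatation of $\phi_\la\circ\phi_{\la'}^{-1}$ is still at most $K(\la,\la')$. Hence the Beltrami form of $\phi_\la$ is continuous in $L^\infty$. Let $\nu_\la$ be its restriction to $K(g)$.

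We have $B_{g_n}\to B_g$ locally uniformly on $\Omega$. All the maps $\phi_{n,\la}\circ B_{g_n}$ have the same Beltrami form $\mu_\la$, so their limit $\phi_\la\circ B_g$ has it too. Next, $\phi_\la g\phi_\la^{-1}$ is a locally uniform limit on $\phi_\la(V'_g)$ of the holomorphic maps $\phi_{n,\la}g_n\phi_{n,\la}^{-1}$. It is therefore holomorphic, and $\nu_\la$ is $g$-invariant.

Thus $\nu$ is a twist, and $\phi_\la$ is, up to an affine map, the map used to define $u^{g,\nu}_\la$. Since
$$\phi_{n,\la}\circ B_{g_n}\circ T_\la^{-1}\to\phi_\la\circ B_g\circ T_\la^{-1}$$
uniformly for $\la\in\overline{\Lambda'}$ and $R/2\le|z|\le2R$, the defects converge uniformly in $\cH$.

By Prop.~\ref{index}, $\ind(u^{g_n})=\ind(u^{g,\nu})=\ind(u^g)$ for large $n$ in the subsequence. This applies to every sequence tending to $g$, which gives the last claim.
\end{proof}

\subsection{Computing the degree}
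\begin{prop}\label{centre}
If $\la_0$ is a centre, then $i_{\la_0}(\chi)$ is the multiplicity of $\la_0$ as a zero of $\la\mapsto E(f_\la)$.
\end{prop}
\begin{proof}
Write $f=f_{\la_0}$ and $u_\la=u^Z_\la$. The functional $E$ is holomorphic on a neighbourhood of $f$ in $\cA$. Define a linear map $J:N_{\la_0}\to\C^k$ by $Ju=dE_f(Lu)$. The map $G_\la$ is conjugate to $Z$, so $E(G_\la)=0$. Prop.~\ref{cpt}(b), applied to arbitrary sequences tending to $\la_0$, gives
$$-E(f_\la)=E(G_\la)-E(f_\la)=J\pi_{\la_0}u_\la+o(\|u_\la\|).$$
By \eqref{third} and Rouch\'e's theorem, it suffices to prove that $J$ is injective.

Suppose $Ju=0$. Let $v=Lu$, and let $\xi_i$ be the derivative of the barycentre $c_i$ in the direction $v$. The equations $dE_f(v)=0$ say that
$$v(c_i)=\xi_{\sigma(i)},\qquad v^{(j)}(c_i)=0\quad(1\le j\le d_i-2).$$
Differentiating the formula $(d_i-1)c_i=\frac1{2\pi i}\oint zf''/f'\,dz$ then gives $\xi_i=-v^{(d_i-1)}(c_i)/f^{(d_i)}(c_i)$. Regard $\xi$ as a function constant on each fibre. It follows that
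$$L(u-\xi)=v-\xi_{\sigma(i)}+\xi_if'$$
vanishes to order at least $d_i$ at $c_i$.

Let $\mathcal Q$ be the Banach space of functions $\Phi$ with $(z-c_i)\Phi\in\cA$. For such $\Phi$, the function $f_*\Phi$ is integrable on $D^+$ and holomorphic away from the $c_i$, so its poles are simple. Thus $f_*$ is a compact operator on $\mathcal Q$. By \eqref{contr}, $f_*-\id$ is injective, and hence onto.

The function $L(u-\xi)\,\Phi/f'$ is holomorphic in $D$. So \eqref{dual} gives $\oint_\gamma(u-\xi)(f_*\Phi-\Phi)\,dz=0$ for all $\Phi\in\mathcal Q$. By surjectivity, $\oint_\gamma(u-\xi)q\,dz=0$ for all $q\in\cA$. Therefore $u=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $\cC_d$ the following fact is due to Branner and Hubbard \cite{BH} and Lavaurs \cite{La}; see also \cite{DP,SW}. We include a proof for arbitrary schemes, by the stretching of \cite{BH}.

\begin{prop}\label{conn}
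The set $\cC$ is compact and connected.
\end{prop}
\begin{proof}
Let $\Gamma(g)$ be the largest value of the Green function of $g\in\cP$ at a critical point. It is continuous, and vanishes exactly on $\cC$. The map $B_g$ is univalent on $|z|>e^{\Gamma(g)}$. So a bound on $\Gamma$ bounds the critical points and the critical values, and $\Gamma$ is proper.

For $s>0$ let $S_sg\in\cP$ be the stretch of $g$. It is the conjugate of $g$ by the quasiconformal map which is $z|z|^{s-1}$ in B\"ottcher coordinates and is conformal a.e.\ on $K(g)$. It is continuous in $s$, and $\Gamma(S_sg)=s\Gamma(g)$. Let $g_n\to g$ and fix $s$. The stretching maps are uniformly quasiconformal, and their Beltrami forms converge a.e.\ off $K(g)$. So every limit of $S_sg_n$ is conjugate to $S_sg$ by a quasiconformal map $z+O(1/z)$ which is conformal off the filled Julia set. Scaling its Beltrami form joins this limit to $S_sg$ within a level set of $\Gamma$.

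Suppose that $\cC$ is disconnected. For small $\eta>0$, the set $\{\Gamma<\eta\}$ is then a disjoint union of open sets $A_1,A_2$, both meeting $\cC$. For each $g$, the path formed by the $S_sg$ with $s\Gamma(g)<\eta$ lies in one of them. This divides $\cP$ into two non-empty sets, and both are closed by the preceding paragraph. That is impossible in $\C^k$.
\end{proof}

The fibres of $\chi$ are finite and carry positive multiplicities, by Section \ref{mult}. By Props.~\ref{index}, \ref{limit} and \ref{conn}, the sum $\cD$ is constant on $\cC$. It is positive because some fibre is non-empty, and Prop.~\ref{centre} computes it. Finally, if $M_f$ is split into finitely many non-empty compact sets, their disjoint neighbourhoods carry proper families. Each of these has degree at least $1$, and the degrees add up to $\cD$. So $M_f$ has at most $\cD$ components. \qed

\section{Families of rational maps contain baby connectedness loci}\label{baby}
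We first construct proper families of degree $1$ near transverse Misiurewicz parameters, adapting the rescaling of McMullen \cite{Mc} to several critical points. Then we deduce Theorem \ref{univ}, and finally we treat real families.

\subsection{Rescaling at a Misiurewicz parameter}\label{resc}
Fix any mapping scheme. Let $(F_t)$ be a holomorphic family of rational maps, with $t$ near $0\in\C^k$. Let $c_i$, $i\in I$, be distinct critical points of $F_0$ of local degrees $d_i$. Assume:
\begin{enumerate}
\item[(M1)] for some $l$, each $p_i=F_0^l(c_i)$ is a repelling periodic point, and $F_0^l$ has local degree $d_i$ at $c_i$;
\item[(M2)] arbitrarily close to $p_i$ there are points $y_i$ with $F_0^{s_i}(y_i)=c_{\sigma(i)}$ and $(F_0^{s_i})'(y_i)\ne0$ for some $s_i$.
\end{enumerate}
Let $q$ be a common period of the $p_i$. Let $\zeta_{i,t}$ be a coordinate, holomorphic in $t$, which linearizes $F_t^q$ at the continuation of $p_i$, and let $\rho_i(t)$ be the multiplier. Take a local coordinate $x$ at $c_i$, and translate it, holomorphically in $t$, to the zero of the $(d_i-1)$-th derivative of $\zeta_{i,t}\circ F_t^l$. Then
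$$A_{i,t}(x):=\zeta_{i,t}\circ F_t^l(x)=\sum_{j\ge0}a_{i,j}(t)x^j,\qquad a_{i,d_i-1}\equiv0.$$
Our last assumption is transversality:
\begin{enumerate}
\item[(M3)] the $k$ functions $a_{i,j}$, $0\le j\le d_i-2$, are local coordinates at $t=0$.
\end{enumerate}

\begin{prop}\label{local}
Under (M1)--(M3), every neighbourhood of $t=0$ contains a baby $\cC$.
\end{prop}
\begin{proof}
Use the functions in (M3) as the parameter $t$, and fix $y_i$ in the disc of linearization. Let $Y_{i,t}$ be the map $F_t^{s_i}\circ\zeta_{i,t}^{-1}$, read in the coordinate $x$ at $c_{\sigma(i)}$. It has a simple zero $\eta_i(t)$, with $\eta_i(0)=\zeta_{i,0}(y_i)$. Put $b_i=Y_{i,0}'(\eta_i(0))$ and $e_i=a_{i,d_i}(0)$; both are non-zero.

\emph{The scales.} For large $n$ set $\omega_i=\log(b_ie_i)+n\log\rho_i(0)$, with fixed choices of the logarithms, and
$$\log\eps_i=-\sum_{m\ge0}\frac{\omega_{\sigma^m(i)}}{d_i\,d_{\sigma(i)}\cdots d_{\sigma^m(i)}}.$$
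The $\eps_i$ are exponentially small in $n$, and
\begin{equation}\label{scale}
b_i\,e_i\,\rho_i(0)^n\,\eps_i^{d_i}=\eps_{\sigma(i)}.
\end{equation}

\emph{The parameters.} Write the elements of $\cP$ as $g_{\alpha,i}(z)=z^{d_i}+\sum_{j\le d_i-2}\alpha_{i,j}z^j$. Let $\Lambda$ be an open ball centred at $0$ containing $\cC$. For $\alpha\in\overline\Lambda$ consider the following equations in $t$:
\begin{align*}
a_{i,0}&=\rho_i(t)^{-n}\big(\eta_i(t)+\alpha_{i,0}\,\eps_{\sigma(i)}/b_i\big),\\
a_{i,j}&=\alpha_{i,j}\,e_i\,\eps_i^{d_i-j}\big(\rho_i(0)/\rho_i(t)\big)^n\qquad(1\le j\le d_i-2).
\end{align*}
On the ball $|t|\le1/n$ the factors $(\rho_i(0)/\rho_i(t))^n$ are bounded, so the right-hand sides are exponentially small. By Rouch\'e's theorem there is exactly one solution $t_n(\alpha)$ in this ball, and it is simple. It is holomorphic in $\alpha$ and exponentially small. The equations also express $\alpha$ as a holomorphic function of $t$, so $t_n$ is an embedding.

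\emph{The return maps.} Let $t=t_n(\alpha)$. Then $(\rho_i(t)/\rho_i(0))^n\to1$, and the equations together with \eqref{scale} give
$$\rho_i(t)^nA_{i,t}(\eps_iz)-\eta_i(t)=\frac{\eps_{\sigma(i)}}{b_i}\big(g_{\alpha,i}(z)+o(1)\big),$$
uniformly for $\alpha\in\overline\Lambda$ and bounded $z$. In particular these orbits stay in the disc of linearization for $n$ periods. So, in the coordinates $x=\eps_iz$, the iterate $F_t^{l+nq+s_i}$ near $c_i$ becomes
$$f_{\alpha,i}(z)=\eps_{\sigma(i)}^{-1}\,Y_{i,t}\big(\rho_i(t)^nA_{i,t}(\eps_iz)\big)=g_{\alpha,i}(z)+o(1).$$

\emph{The family.} Take $r$ large, and then $n$ large. On the annulus $\frac12r^{1/d_i}\le|z|\le2r^{1/d_i}$, a branch of $f_{\alpha,i}^{1/d_i}$ is univalent and, after scaling the annulus to unit size, $C^1$-close to the identity. Let $j_\alpha$ be its inverse. Set $U_\alpha=V$, and let $U'_\alpha$ be the disc bounded by $j_\alpha(\partial V')$. Let $\beta$ be a radial cut-off function, equal to $1$ near $\partial V'$ and supported in $\frac34r^{1/d_i}<|z|<\frac32r^{1/d_i}$, with gradient $O(r^{-1/d_i})$. Then $T_\alpha=\id+\beta\cdot(j_\alpha-\id)$ is a tubing for $f_\alpha:U'_\alpha\to U_\alpha$.

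For $\alpha$ near $\partial\Lambda$, some critical point of $g_\alpha$ leaves $\overline V$ within a bounded number of steps. For large $n$ some critical point of $f_\alpha$ then escapes too, so the family is proper. Finally, $E(f_\alpha)$ converges uniformly on $\overline\Lambda$ to $E(g_\alpha)=(j!\,\alpha_{i,j})_{i,j}$. By Rouch\'e's theorem there is exactly one centre, and it is simple. Theorem \ref{main} gives $\cD=1$.
\end{proof}

\subsection{Proof of Theorem \ref{univ}}
We use the following theorem of Dujardin \cite{Du}. The support of $\mathcal T_1\wedge\dots\wedge\mathcal T_m$ is the closure of the set of parameters at which $c_1,\dots,c_m$ fall transversely onto repelling cycles. Transversality means that the functions $a_i(t)=\zeta_{i,t}(F_t^l(c_i(t)))$ vanish at the parameter and have independent differentials there. Let $t_0$ be such a parameter. It suffices to find parameters arbitrarily close to $t_0$ to which Prop.~\ref{local} applies.

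Let $X_0$ be the set of parameters where one of the following happens: the $c_i$ are not distinct and simple; some $F_t^j(c_i)$ with $1\le j\le l$ is critical; some $c_i$ is a critical value of $F_t^2$. Since the $c_i$ are free, $X_0$ is a proper analytic subset.

Choose a repelling cycle of $F_{t_0}$ which meets no critical orbit. In each disc of linearization choose an iterated preimage of this cycle, different from $p_i$. Let $\tau_i(t)\neq0$ be the $\zeta_{i,t}$-coordinate of its continuation.

Complete $a_1,\dots,a_m$ to coordinates on a small polydisc centred at $t_0$. For large $n$, the hypersurfaces $a_1=\rho_1^{-n}\tau_1$ are disjoint graphs over the other coordinates, and they converge to $\{a_1=0\}$. Only finitely many of them lie in $X_0$. Choose one which does not, and repeat the argument inside it with $a_2,\dots,a_m$. We find $t_1\notin X_0$, as close to $t_0$ as we wish, where
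$$a_i=\rho_i^{-n_i}\tau_i\qquad(1\le i\le m)$$
with all the $n_i$ large. The differentials of these equations are close to the $da_i$, hence independent. So at $t_1$ each $c_i$ falls transversely onto the chosen cycle, and meets no further critical point on the way. This gives (M1) and (M3), with a larger $l$, on an $m$-dimensional submanifold through $t_1$.

It remains to check (M2) for $F=F_{t_1}$. Each $c_j$ has $d^2$ distinct preimages under $F^2$, and $F^2$ is unramified at them. Since $c_j$ is not periodic, each critical orbit contains at most one of these preimages. As $d^2>2d-2$, one of them lies on no critical orbit. It belongs to the Julia set, so its iterated preimages are dense in the Julia set, and they all reach $c_j$ with non-zero derivative. \qed

\subsection{Real families contain baby Tricorns}
Recall that the Tricorn is the set of $c\in\C$ for which the orbit of $0$ under $\bar z^2+c$ is bounded.

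\begin{cor}\label{tricorn}
Let $(F_t)$, with $t$ near $0\in\C^2$, be a holomorphic family of rational maps such that $F_{\bar t}\circ\kappa=\kappa\circ F_t$ for an antiholomorphic involution $\kappa$ of the sphere. Let $c_1\neq c_2=\kappa(c_1)$ be simple critical points of $F_0$ satisfying (M1)--(M3), where $\sigma$ exchanges $1$ and $2$.

Then arbitrarily close to $0$ there is a disc of real parameters on which some $\kappa\circ F_t^N$ has an antiholomorphic quadratic-like restriction near $c_1$, and straightening is a bijection from the connectedness locus of these restrictions onto the Tricorn.
\end{cor}
\begin{proof}
In Section \ref{resc}, make every choice for $i=2$ the mirror image under $\kappa$ of the choice for $i=1$. Then $s_1=s_2$ and $\eps_2=\overline{\eps_1}$. Put $N=l+nq+s_1$, $\alpha^*=(\overline{\alpha_2},\overline{\alpha_1})$ and $\iota(i,z)=(3-i,\bar z)$.

By uniqueness of $t_n$, the parameters $t_n(\alpha)$ and $t_n(\alpha^*)$ are complex conjugate in the original coordinates. So $t_n(\alpha)$ is real exactly when $\alpha=\alpha^*$. The map $\iota$ conjugates $f_\alpha$, $T_\alpha$ and $g_\alpha$ to $f_{\alpha^*}$, $T_{\alpha^*}$ and $g_{\alpha^*}$. Hence
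$$h_{\alpha^*}=\iota\, h_\alpha\,\iota,\qquad\chi(\alpha^*)=\chi(\alpha)^*.$$
Since $\chi:M_f\to\cC$ is a bijection, it restricts to a bijection between the fixed sets of $*$.

The fixed points of $*$ in $\cC$ are the pairs $(\bar c,c)$ with $c$ in the Tricorn. If $\chi(\alpha)=(\bar c,c)$, then $h_\alpha$ commutes with $\iota$. It therefore conjugates $\iota\circ f_\alpha$ on the first fibre, which is $\kappa\circ F_t^N$, to $\bar z^2+c$.
\end{proof}

\end{document}
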